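# Specialization of algebraic cycles and the Gauss point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a one-parameter family of smooth projective varieties has only finitely many fibers on which some transcendental cycle of the family becomes algebraically trivial. It follows that Silverman's specialization theorem holds in every codimension, with no hypothesis on the height pairing.

## §1. Introduction: the statement and an outline

**1.1.** *The class of a cycle.* Let $S$ be a smooth connected curve over $\mathbb C$ and $f:X\to S$ a smooth projective map. Chow groups have $\mathbb Q$-coefficients. Fix $m$ and set $H:=R^{2m-1}f_*\mathbb Q(m)$, a variation of Hodge structures of weight $-1$. Let $CH^m(X)_0$ be the group of cycles that are homologically trivial on the fibers. The normal function of $z\in CH^m(X)_0$ is an admissible extension
$$0\to H\to E(z)\to\mathbb Q(0)\to0 .$$
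We denote by $cl(z)\in H^1(S,H)$ its class as an extension of local systems.

Let $H^{ab}\subset H$ be the largest subvariation of type $\{(0,-1),(-1,0)\}$. Call $z$ *transcendental* if $cl(z)$ has nonzero image in $H^1(S,H/H^{ab})$.

In the Zariski closure of the monodromy group of $E(z)$, the elements acting trivially on $H$ are translations. They form a local subsystem $V_z\subset H$.

**Lemma.** *$V_z$ is a subvariation, and $z$ is transcendental if and only if $V_z\otimes\mathcal O_S\not\subset F^{-1}$.*

*Proof.* By Deligne's semisimplicity theorem, $V_z$ is the unipotent radical of the monodromy group. So it is the smallest subsystem such that $cl(z)$ dies in $H^1(S,H/V_z)$. The generic Mumford–Tate group normalizes it by [An, Theorem 1], so it is a subvariation. Now use Hodge symmetry. $\square$

**1.2.** *Heights.* The height pairing of Beilinson and Bloch [B1], [Bl] is meant to detect when homologically trivial cycles are nonzero or independent. In [B2] Beilinson expresses the heights of Bloch's cycles as periods of limit Hodge structures. Such cycles come in families, and one wants to know on which fibers they survive.

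For divisors the answer is Silverman's theorem [Si]: sections of an abelian scheme that are independent modulo constants stay independent outside a set of bounded height. The proof compares Néron–Tate heights on the fibers with a height on $S$. In higher codimension the real-valued pairing is conjectural. The pairing available in [B2, 1.3] takes values in $\mathbb R/\mathbb Q\log|k^\times|$, where inequalities make no sense. We obtain the specialization theorem by another route, which gives finiteness for transcendental cycles.

**1.3.** *Statement of the theorem.* Call $s\in S(\mathbb C)$ *exceptional* if there is a transcendental $z\in CH^m(X)_0$ whose restriction $z_s$ to $X_s$ is algebraically equivalent to zero.

**Theorem.** *There are only finitely many exceptional points.*

The cycle $z$ may depend on $s$, so a single finite set accounts for all linear relations in the Griffiths groups of the fibers. This is a statement of Zilber–Pink type. Nothing is assumed about the degenerations of $f$ or its field of definition. The proof is not effective.

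**1.4.** *Lefschetz pencils.* The next statement is due to Griffiths [Gr] for very general $s$.

**Corollary.** *Let $\{W_s\}$ be a Lefschetz pencil on a smooth projective variety $W$ of dimension $2m$. Suppose that the vanishing cohomology has a Hodge type other than $(m,m-1)$ and $(m-1,m)$. Then for all but finitely many $s$, no codimension $m$ cycle on $W$ with nonzero cohomology class is algebraically trivial on $W_s$.*

*Proof.* A cycle which is algebraically trivial on a smooth $W_s$ has primitive class. Primitive cohomology embeds into $H^1$ of the smooth locus of the pencil with coefficients in the vanishing cohomology [Gr], [K1]. That local system is irreducible, so a nonzero primitive class gives a transcendental cycle. $\square$

**1.5.** *Silverman's theorem in any codimension.*

**Corollary.** *Suppose $f$ is defined over $\overline{\mathbb Q}$. Let $\Gamma\subset CH^m(X)_0$ be a subspace on which $cl$ is injective, and let $\Delta\subset S(\overline{\mathbb Q})$ be the set of $s$ for which $\Gamma\to CH^m(X_s)$ is not injective.*

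*(i) $\Delta$ has bounded height.*

*(ii) $\Delta$ is finite if no $V_z$, $z\in\Gamma$, has rank two.*

*Proof.* The space $\Gamma$ is finite-dimensional. By the theorem we may replace it by the subspace of those $z$ with $V_z\subset H^{ab}$.

The variation $H^{ab}$ is a direct summand of $H$ and is the homology of an abelian scheme $\mathcal J/S_{\mathbb C}$. The $H^{ab}$-component of the normal function of $z$ is an algebraic section $\nu_z\in\mathcal J(S)\otimes\mathbb Q$ (see [Sai]). It has class $cl(z)$, and $z_s=0$ implies $\nu_z(s)=0$.

Spread $\mathcal J$ and these sections over $S\times T$, where $T$ is an irreducible $\overline{\mathbb Q}$-variety whose generic point gives the original data. For $s\in S(\overline{\mathbb Q})$, a relation $\nu_z(s)=0$ then holds over all of $T$. Specializing to a point of $T(\overline{\mathbb Q})$ does not change the local systems or the classes. So we may assume that $\mathcal J$ and the $\nu_z$ are defined over $\overline{\mathbb Q}$.

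No nonzero $\nu_z$ is constant, so the geometric Néron–Tate form is positive definite on $\Gamma\otimes\mathbb R$. By [Si] it is the limit of $\hat h(\nu_z(s))/h(s)$ as $h(s)\to\infty$. This gives (i).

For (ii), choose a basis $z_1,\dots,z_r$ of $\Gamma$. After a finite base change, let $\mathcal B\subset\mathcal J^r$ be the smallest abelian subscheme containing a multiple of the section $(\nu_{z_i})$. A nonzero integral combination $z$ of the $z_i$ defines a map $\mathcal B\to\mathcal J$. The homology of its image contains $V_z$, so its kernel is a flat subgroup scheme of codimension $\ge2$. By [BC, Theorem 1.1], our section meets the union of all such subgroup schemes in a finite set. $\square$

**1.6.** *Earlier work.* For sections of abelian schemes, finiteness theorems of this kind were proved by Masser and Zannier [MZ] for a fixed section, and by Barroero and Capuano [BC] for varying relations. Their proofs use heights and point counting on the abelian scheme. Gao and Zhang [GZ] proved a height inequality for the Ceresa and Gross–Schoen cycles, whose heights are defined unconditionally. For points of bounded degree, our theorem follows from the open image theorem of Cadoret and Tamagawa [CT], which we use.

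Counting special points residue disc by residue disc goes back to the work of Coleman [Co] and Buium [Bu] on torsion points. Dogra [Do] applies $p$-adic methods to unlikely intersections in tori.

**1.7.** *Outline of the proof.* Exceptional points are algebraic over a field of definition $k$ of $f$. By [CT] it suffices to bound their degrees, that is, the number of their conjugates in $S(\overline{\mathbb Q}_p)$. In a closed $p$-adic disc these conjugates are zeros of a function from a fixed finite-dimensional space. So if the degrees are unbounded, some conjugates tend to the Gauss point.

The Hodge–Tate grading of the stalk at $s$ is continuous in $s$ only up to a one-parameter unipotent group. Still, algebraic triviality leaves a closed condition in the limit. At the Gauss point this condition contradicts the fact that the monodromy contains all translations by $V_z$.

The limit may degenerate, because the vector lifting $z$ can go to infinity. We deal with this by using two primes. Degeneration at $\ell$ forces the conjugates at $p$ into generic residue discs, and there the limit can be renormalized.

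## §2. Passage to $\ell$-adic sheaves

**2.1.** Choose finitely many cycles whose classes span $cl(CH^m(X)_0)$, and let $Z$ be the union of their supports. We may replace $S$ by a finite étale cover of a dense open subset, keeping only the cycles that come from the original family. This does not change the $V_z$. By semistable reduction we may assume the following.

(a) The largest subsystem $H^0\subset H$ with finite monodromy is constant.

(b) The components of $Z$ have irreducible, pairwise distinct fibers of codimension $m$.

(c) $X\smallsetminus Z\to S$ extends to a proper, log smooth, semistable map $\bar Y\to\bar S$ of smooth projective varieties with normal crossings boundaries.

We call the points of $\bar S\smallsetminus S$ cusps.

The summand $V_z\cap H^0$ of $V_z$ is the image of a morphism of Hodge structures $H_1(S)\to H^0$, so it lies in $H^{ab}$. Thus transcendence can be read in $H_{\mathbb Q}:=H/H^0$. From now on $V_z$ means its image there.

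Let $\Lambda_{\mathbb Q}$ be the space of fiberwise homologically trivial codimension $m$ cycles supported on $Z$. Let $E_{\mathbb Q}$ be the local system with stalks $H^{2m-1}(X_s\smallsetminus Z_s,\mathbb Q(m))/H^0$. The Gysin sequence gives
$$0\to H_{\mathbb Q}\to E_{\mathbb Q}\to\Lambda_{\mathbb Q}\to0. \tag{2.1.1}$$
Its pullback by $z\in\Lambda_{\mathbb Q}$ is $E(z)/H^0$. Every cycle of the original family has the same class as an element of $\Lambda_{\mathbb Q}$.

**2.2.** Fix a finitely generated field $k\subset\mathbb C$ over which these data, the components of $Z$ and the cusps are defined. For a prime $q$, let $E_q$ be the $q$-adic version of $E_{\mathbb Q}$, a lisse sheaf on $S_k$.

Let $E$ be any lisse quotient of $E_q$. In this context $H\subset E$ denotes the image of $H_q$, and $\Lambda:=E/H$ is a trivial sheaf. The sheaf $H$ is geometrically semisimple and has no geometric invariants.

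The unipotent radical of the geometric monodromy group of $E$ is a lisse subsheaf $U\subset\mathrm{Hom}(\Lambda,H)$ on $S_k$. For nonzero $c\in\Lambda$ set $V_c:=U(c)$. The sheaf $E/V_c$ has a unique geometrically invariant vector over $c$. By uniqueness this vector is invariant under $\pi_1(S_k)$. So there is a subsheaf $E_c\subset E$ which is an extension of $\mathbb Q_qc$ by $V_c$.

**2.3.** For an abelian variety $J$ over a field $F$ and $P\in J(F)\otimes\mathbb Q$, let $K_q(P)$ be the Kummer extension of $\mathbb Q_q$ by the rational Tate module $V_qJ$.

Let $F\supset k$ and $z\in\Lambda_{\mathbb Q}$. We say that $s\in S(\bar F)$ is *Kummer for $z$ at $q$* if, over a finite extension of $F(s)$, there are $J$, $P$ and a Galois-equivariant map
$$K_q(P)\to E_{q,s} \tag{2.3.1}$$
which sends $V_qJ$ to $H_{q,s}$ and induces $1\mapsto z$. This property is preserved by conjugation over $F$ and by extension of $F$.

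**Lemma.** *Let $s$ be exceptional.*

*(i) The image of $\mathrm{Gal}(\overline{k(s)}/k(s))$ in $GL(E_{q,s})$ is not open in the image of $\pi_1(S_k)$. In particular $s\in S(\bar k)$.*

*(ii) There is a transcendental $z\in\Lambda_{\mathbb Q}$ for which $s$ is Kummer at every $q$.*

*Proof.* Let $z'$ be a transcendental cycle with $z'_s$ algebraically trivial, and take $z\in\Lambda_{\mathbb Q}$ of the same class. The cycle $z'_s$ is the image, under a correspondence, of a point $P\in J\otimes\mathbb Q$, where $J$ is the Jacobian of a curve. All this is defined over a finitely generated $k'\supset k(s)$.

Since $H_q$ has no geometric invariants, $H^1(S_{k'},H_q)$ embeds in $H^1(S_{\mathbb C},H_q)$. So $z$ and $z'$ define the same extension on $S_{k'}$. Functoriality of the $q$-adic Abel–Jacobi map [J, §9] now gives (2.3.1) over $k'$.

The image $A$ of (2.3.1) is Galois stable and contains a vector over $z$. If the Galois image were open, $A$ would be $U$-stable and hence would contain $V_z\otimes\mathbb Q_q$. Then $V_{z,s}$ would lie in the image of $H_1(J,\mathbb Q)$, contrary to the lemma in 1.1. This proves (i).

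For (ii), spread $J$, $P$ and (2.3.1) over a normal $k(s)$-variety with function field $k'$, and restrict to a closed point. $\square$

**2.4. Lemma.** *There are only finitely many exceptional points of any given degree over $k$.*

*Proof.* The Lie algebra of the geometric monodromy group of $E_q$ is an extension of a semisimple algebra by $U$. It has no invariants in $U$, by 2.1(a). So it is perfect, and therefore equals the Lie algebra of the $q$-adic geometric image. For such a sheaf on a curve over a finitely generated field of characteristic zero, [CT, Theorem 1.1] says that the Galois image is open at all but finitely many points of any given degree. Now apply the lemma in 2.3. $\square$

## §3. The crystalline setting

**3.1.** *A reminder on Faltings' theory.* The data of 2.1 spread out, with all their smoothness properties, over a finitely generated subring of $k$. By [Ca] this ring embeds in $\mathbb Z_p$ for infinitely many $p$. Call such a $p$, with a chosen embedding, *good* if it exceeds a constant depending only on $\dim X$ and $\mathrm{rk}\,E_{\mathbb Q}$. The constant is chosen so that all tensor constructions on $E$ used in 3.2 and 4.1 have Hodge filtration of length $<p-2$.

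In §§3–4 we fix a good $p$ and a quotient $E$ of $E_p$ as in 2.2. Let $\bar{\mathcal S}/\mathbb Z_p$ be the smooth model of $\bar S$.

We use the following results of Faltings [F, Chapter II and Theorem 6.2]; see [LYZ] for details of the logarithmic case. Logarithmic Fontaine–Laffaille modules on $\bar{\mathcal S}$ in the above range embed, exactly and fully faithfully, into $\mathbb Z_p$-local systems on $S_{\mathbb Q_p}$. The image is closed under subquotients. It contains the higher direct images for the families of 2.1, which correspond to logarithmic de Rham cohomology, compatibly with the Gysin sequence.

Call the resulting $\mathbb Q_p$-sheaves *crystalline*. For a crystalline $L$, the script letter $\mathcal L$ denotes the corresponding filtered bundle on $\bar S_{\mathbb Q_p}$, with its logarithmic connection and Frobenius structure $\varphi$. The functor $L\mapsto\mathcal L$ is exact, strict for filtrations, and compatible with tensor operations. We take it covariant. The *degrees* of $L$ are the $i$ with $\mathrm{gr}^i_F\mathcal L\neq0$, so Tate modules of abelian varieties have degrees $0$ and $-1$.

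A *chart* is an affine open $\mathrm{Spf}\,R$ of the formal completion of $\bar{\mathcal S}$, with an algebraic étale coordinate $t$ whose zeros are the cusps in the chart. We write $\nabla$ for $\nabla_{t\,d/dt}$. Let $\bar R$ be the normalization of $R$ in the universal cover of $R[1/pt]$, and $\Pi$ its Galois group.

Choose compatible $p$-power roots $t^\flat$ of $t$ and $\epsilon$ of $1$, and write $\gamma t^\flat=\epsilon^{a(\gamma)}t^\flat$ for $\gamma\in\Pi$. View $L$ as a $\Pi$-module. The correspondence provides an isomorphism
$$L\otimes B_{\rm cris}(\bar R)\;\simeq\;\mathcal L\otimes_RB_{\rm cris}(\bar R), \tag{3.1.1}$$
where $R\to B_{\rm cris}(\bar R)$ sends $t$ to $[t^\flat]$. It respects $\varphi$ and the filtrations, and $\gamma$ acts on the right side by $\exp(a(\gamma)\log[\epsilon]\,\nabla)\circ(1\otimes\gamma)$.

**3.2.** Call $c\in\Lambda$ *transcendental* if $V_c$ has a degree $\le-2$, that is, if $\mathcal V_c\not\subset F^{-1}$.

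**Lemma.** *(i) $\mathcal U$ is the unipotent radical of the differential Galois group of $\mathcal E$. Hence a $\nabla$-stable subbundle of $\mathcal E$ which contains a vector over $c$ contains $\mathcal V_c$.*

*(ii) If $E=E_p$, the two notions of transcendence agree on $\Lambda_{\mathbb Q}$.*

*(iii) There is a horizontal filtered projector $\pi:\mathcal H\to\mathcal V_c$.*

*Proof.* Assertion (i) passes to quotients, so assume $E=E_p$. The bundle attached to $H^0$ has trivial connection and the same rank as $H^0$. So it is the fixed part of de Rham cohomology, and $\mathcal E$ is the de Rham version of (2.1.1).

The extension of $\mathbb Q_p$ by $\mathrm{Hom}(\Lambda,H)$ defined by $E$ splits modulo $U$. So its de Rham version splits modulo $\mathcal U$, and $\mathcal U$ contains the unipotent radical. Since the singularities are regular, that radical has the same rank as its Betti analog, which is $\mathrm{rk}\,U$. This proves (i).

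It follows that $\mathcal V_z=\mathcal U(z)$ is the de Rham version of $V_z$ for $z\in\Lambda_{\mathbb Q}$, whence (ii).

By geometric semisimplicity, the restriction map $\mathrm{Hom}(H,V_c)\to\mathrm{End}(V_c)$ is surjective on geometric invariants. These invariants are pulled back from $\mathrm{Spec}\,\mathbb Q_p$, so their filtered bundles are constant. By strictness, the identity of $\mathcal V_c$ lifts to a horizontal section of $F^0\mathrm{Hom}(\mathcal H,\mathcal V_c)$. $\square$

**3.3. Proposition.** *Let $B$ be a residue disc of $\bar S(\overline{\mathbb Q}_p)$ and $B'\subset B$ a closed disc of radius $<1$. For transcendental $z\in\Lambda_{\mathbb Q}$, the number of points of $B'$ that are Kummer for $z$ at $p$ is bounded independently of $z$.*

*Proof.* Take $E=E_p$. The Frobenius structure trivializes $\mathcal E$ on $B$ (Dwork's trick). Thus $\mathcal E|_B=D\otimes\mathcal O_B$, with constant $\varphi$ and connection $d+\rho\,d\log t$. Here $\rho$ is nilpotent, and $\rho=0$ unless $B$ contains a cusp. The space of horizontal sections on $B$ is $D^0:=\ker\rho$.

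Specialize (3.1.1) at a point $s\in B$ which is not a cusp. We get $E_s\otimes B_{\rm cris}=D\otimes B_{\rm cris}$, with the Galois action twisted by $\exp(a(\gamma)\log[\epsilon]\rho)$. Hence $D_{\rm cris}(E_s)=D^0$ up to an unramified extension of scalars. Its Hodge filtration is obtained by evaluating sections at $s$.

The part of $D^0$ that lies in $\mathcal H$ has Frobenius weights $\le-1$. For a disc without a cusp this is the theorem of Katz and Messing. At a cusp it follows from purity of the monodromy filtration [Cr, Theorem 10.8]. So there is at most one $\varphi$-invariant section $e_z\in D^0\otimes\mathbb Q_p^{\rm nr}$ over $z$.

Let $s\in B$ be Kummer for $z$. Kummer classes lie in $H^1_e$ [BK, 3.11], so $D_{\rm cris}(K_p(P))$ has a $\varphi$-invariant vector over $1$. This vector lies in $F^{-1}$, since $K_p(P)$ has degrees $0$ and $-1$. By (2.3.1), $e_z$ exists and $e_z(s)\in F^{-1}$.

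The section $e_z$ does not lie in $F^{-1}$ identically. Otherwise, differentiating the equations of $F^{-1}$, we would find it in a $\nabla$-stable algebraic subbundle of $F^{-1}\mathcal E$. That subbundle would contain $\mathcal V_z$ by 3.2(i), contrary to 3.2(ii).

So the points in question are zeros of a nonzero coordinate of $e_z \bmod F^{-1}$. These coordinates belong to a finite-dimensional space of analytic functions on $B$ which does not depend on $z$.

Enlarge $B'$ so that its radius lies in $p^{\mathbb Q}$, and choose a basis of this space which is orthonormal for the sup norm on $B'$. The reductions of the basis vectors are linearly independent polynomials. By Weierstrass preparation, the largest of their degrees bounds the number of zeros in $B'$ of every nonzero function in the space. $\square$

**3.4.** *The Hodge–Tate isomorphism.* Fix a chart and set $\mathcal O:=\widehat{\bar R}[1/p]$. On $\mathrm{gr}\,\mathcal L$ we have the grading operator $\Theta$ and the Higgs field $\theta:=\mathrm{gr}\,\nabla$, of degree $-1$. Taking $\mathrm{gr}^0$ of (3.1.1), and trivializing the Tate twists by $\epsilon$, we get
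$$L\otimes\mathcal O\;\simeq\;\mathrm{gr}\,\mathcal L\otimes_R\mathcal O . \tag{3.4.1}$$
Here $\gamma\in\Pi$ acts on the right side by $\exp(a(\gamma)\theta)\,\chi(\gamma)^{-\Theta}\circ(1\otimes\gamma)$, where $\chi$ is the cyclotomic character. In particular, anything defined over $R$ and stable under the groups generated by $\Theta$ and $\theta$ is Galois stable.

Let $\mathcal M$ be the Berkovich spectrum of $\mathcal O$. It is compact, and $\Pi$ acts transitively on its fibers over the spectrum of $R[1/p]$.

**Lemma.** *Let $\xi\in\mathcal M$ lie over $s\in S(\overline{\mathbb Q}_p)$. Under (3.4.1) at $\xi$, the Hodge–Tate grading of $L_s\otimes\mathbb C_p$ is the image of the standard grading by $\exp(\kappa\theta)$, for some $\kappa\in\mathbb C_p$.*

*Proof.* In $B_{\rm dR}^+$ we have $t(s)=[t^\flat(\xi)]\exp(\lambda)$ with $\lambda\in\mathrm{Fil}^1$. The de Rham comparison isomorphism for $L_s$ differs from the specialization of (3.1.1) by the Taylor series $\exp(\lambda\nabla)$. Take $\mathrm{gr}^0$. $\square$

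## §4. The Gauss point

**4.1.** *A closed condition.* Fix a chart and an integer $n\ge0$. Let $\mathrm{Fl}$ be the variety of pairs of subspaces $N\subset A$ of $E$ with $N\subset H$, $\dim N=n$ and $\dim A=n+1$. We use the same notation with $E$ replaced by $\mathcal E$ or $\mathrm{gr}\,\mathcal E$.

Call a pair in $\mathrm{gr}\,\mathcal E$ *small* if it is graded and lies in degrees $0$ and $-1$. Over the fraction field of $R$, let $\mathcal Z\subset\mathrm{Fl}$ be the Zariski closure of the set of all $\exp(\kappa\theta)(N,A)$ with $(N,A)$ small. Set
$$\mathcal G_\kappa:=\exp(\kappa\theta)(\mathrm{gr}^0\mathcal H\oplus\mathrm{gr}^{-1}\mathcal H).$$
Let $\mathcal G_\infty$ be the limit of these subspaces at $\kappa=\infty$. It is graded, $\theta$-stable, and defined over $\mathbb Q_p(S)$.

**Lemma.** *Every geometric point $(N,A)$ of $\mathcal Z$ is of one of two kinds:*

*(I) it is the image of a small pair by some $\exp(\kappa\theta)$;*

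*(II) it satisfies $\theta A\subset A$, $\theta^2A=0$ and $N\subset\mathcal G_\infty$.*

*Proof.* Pairs of kind (I), together with $\kappa$, form a closed subset of $\mathbb A^1\times\mathrm{Fl}$. On it one has
$$(\Theta+\kappa\theta)A\subset A,\qquad(\Theta+\kappa\theta)(\Theta+1+\kappa\theta)A=0,\qquad N\subset\mathcal G_\kappa .$$
Its closure in $\mathbb P^1\times\mathrm{Fl}$ maps onto $\mathcal Z$, and at $\kappa=\infty$ these conditions become (II). $\square$

Embed $\mathrm{Fl}$ by the Plücker vector $\omega(N,A)\in\wedge^nH\otimes\wedge^{n+1}E$. The degree of $\mathcal Z$ is bounded in terms of $\mathrm{rk}\,E$. So $\mathcal Z$ is cut out, as a set, by forms of a degree $d$ bounded in the same way. Put
$$L:=\mathrm{Sym}^d(\wedge^nH\otimes\wedge^{n+1}E).$$
Let $\mathcal I\subset(\mathrm{gr}\,\mathcal L)^\vee$ be the $R[1/p]$-module of forms that vanish on $\mathcal Z$. It is graded and $\theta$-stable. The scheme of small pairs is smooth over $R[1/p]$, so $\mathcal I$ vanishes on pairs of kind (I) in every fiber.

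For $\xi\in\mathcal M$, let $L_\xi\subset L$ be the $\mathbb Q_p$-subspace of vectors killed by $\mathcal I$ at $\xi$, via (3.4.1). It has three properties.

(a) The set $\{(\xi,w):w\in L_\xi\}$ is closed in $\mathcal M\times L$.

(b) $L_{\gamma\xi}=\gamma L_\xi$ for $\gamma\in\Pi$.

(c) Suppose $\xi$ lies over $s\in S(\overline{\mathbb Q}_p)$. Let $N\subset A\subset E_s$ be stable under an open subgroup of the Galois group, with Hodge–Tate degrees in $\{0,-1\}$. Then $\omega(N,A)^d\in L_\xi$.

Property (a) holds because the absolute values of elements of $\mathcal O$ are continuous on $\mathcal M$. Properties (b) and (c) follow from 3.4.

**4.2.** Let $\mathcal K$ be the completion of $\mathbb Q_p(S)$ for the Gauss norm, and $C$ the completion of its algebraic closure. A point $\xi\in\mathcal M$ over the Gauss point comes from a map $\mathcal O\to C$. This map makes $E$ a representation of $G_{\mathcal K}:=\mathrm{Gal}(\bar{\mathcal K}/\mathcal K)$.

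By (3.1.1), this representation is crystalline in the sense of [Br]. Hence so is every object $M$ of the Tannakian category it generates. By loc. cit., $M\mapsto D(M)$ is an exact tensor functor to filtered $(\varphi,\nabla)$-modules over $\mathcal K$, strict for filtrations, with $D(E)=\mathcal E_{\mathcal K}$. The Hodge and Newton degrees of $D(M)$ are equal, and (3.4.1) extends to a functorial isomorphism $M\otimes C\simeq\mathrm{gr}\,D(M)\otimes C$.

Let $\Omega\supset\mathcal K$ be an algebraically closed differential field over which $\mathcal E$ has a horizontal basis. Consider subsets of a flag variety of $\mathcal E_\Omega$.

- A subvariety is *flat* if, in horizontal coordinates, it is defined over the constants of $\Omega$. A subvariety with $\nabla$-stable ideal is flat.
- A constructible subset is *rational* if it comes from the flag variety of $\mathcal E$ over $\mathbb Q_p(S)$.

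**Lemma.** *Let $\Sigma$ be flat, $Y$ rational, and $u$ an element of the differential Galois group. Then $u\Sigma\cap Y$ and $\Sigma\cap Y$ have the same dimension, and one is empty if and only if the other is.*

*Proof.* In horizontal coordinates, $Y$ is defined over the Picard–Vessiot field. Its differential automorphisms fix $\Sigma$ and carry $Y$ to all its translates by the differential Galois group. Conjugate sets have the same dimension. $\square$

By 3.2(i), for every horizontal $v\in\mathcal V_{c,\Omega}$ there is such a $u$ which fixes $\mathcal H$ pointwise and adds $v$ to the vectors over $c$.

**4.3. Proposition.** *Let $\xi$ lie over the Gauss point, and let $(N,A)\in\mathrm{Fl}(\mathbb Q_p)$. Suppose $A$ maps onto a line in $\Lambda$ spanned by a transcendental $c$. Then $\omega(N,A)^d\notin L_\xi$.*

*Proof.* Otherwise $(N,A)$ defines a point of $\mathcal Z(C)$. If it is of kind (I), or of kind (II), then so are all its $G_{\mathcal K}$-translates, by 3.4. We exclude both cases.

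*(a) Kind (II).* Let $N'\subset A'$ be the $G_{\mathcal K}$-subrepresentations generated by $N$ and $A$, and put $\mathcal N:=D(N')$ and $\mathcal A:=D(A')$. Since $A\cap H=N$ and $\theta$ takes values in $\mathrm{gr}\,\mathcal H$, we have
$$\theta(\mathrm{gr}\,\mathcal A)\subset\mathrm{gr}\,\mathcal N\subset\mathcal G_\infty,\qquad\theta^2(\mathrm{gr}\,\mathcal A)=0 .$$
By the first inclusion, $\mathcal B:=\mathcal N+F^0\mathcal A$ is $\nabla$-stable. It satisfies $\mathrm{gr}^{<0}\mathcal B\subset\mathcal G_\infty$, and also
$$F^0\mathcal B\ \text{contains a vector over }c,\qquad\theta^2(\mathrm{gr}^0\mathcal B)=0. \tag{4.3.1}$$
Conditions (4.3.1) define a rational subset of a Grassmannian. By the lemma in 4.2 they hold for every $u\mathcal B$.

Choose $e\in F^0\mathcal B$ over $c$ and put $\mathcal B_0:=\mathcal B\cap\mathcal H$. For horizontal $v\in\mathcal V_{c,\Omega}$ and the corresponding $u$, we have $u\mathcal B=\mathcal B_0+\Omega(e+v)$. So (4.3.1) for $\mathcal B$ and $u\mathcal B$ gives $v\in\mathcal B_0+F'$, where $F'\subset F^0\mathcal H$ is the preimage of $\ker\theta^2\subset\mathrm{gr}^0\mathcal H$.

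Horizontal vectors span $\mathcal V_{c,\Omega}$, so $\mathcal V_c\subset\mathcal B_0+F'$. Therefore
$$\mathrm{gr}^{<0}\mathcal V_c\subset\mathcal G_\infty,\qquad\theta^2(\mathrm{gr}^0\mathcal V_c)=0 .$$
A vector of $\mathrm{gr}^0\mathcal H$ killed by $\theta^2$ lies in every $\mathcal G_\kappa$, hence in $\mathcal G_\infty$. Thus $\mathrm{gr}^{\le0}\mathcal V_c\subset\mathcal G_\infty$.

On the other hand, by 3.2(iii), $\mathrm{gr}\,\mathcal V_c$ is a graded $\theta$-stable direct summand of $\mathrm{gr}\,\mathcal H$. All $\mathcal G_\kappa$, $\kappa\in\mathbb P^1$, decompose accordingly, so
$$\dim(\mathcal G_\infty\cap\mathrm{gr}\,\mathcal V_c)=\dim\mathrm{gr}^0\mathcal V_c+\dim\mathrm{gr}^{-1}\mathcal V_c .$$
Hence $V_c$ has no degree $\le-2$, a contradiction.

*(b) Kind (I).* Let $\mathrm{Fl}_c\subset\mathrm{Fl}$ consist of the pairs whose larger space maps onto the line of $c$. Let $\Sigma\subset\mathrm{Fl}_c$ be the Zariski closure of the $G_{\mathcal K}$-orbit of $(N,A)$.

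The homogeneous ideal of $\Sigma$ is a sum of $G_{\mathcal K}$-representations. Applying $D$ and $\mathrm{gr}\,D$ to it, we get subvarieties $\Sigma_{\rm dR}$ and $\Sigma_{\rm gr}$ of the varieties $\mathrm{Fl}_c$ for $\mathcal E_{\mathcal K}$ and $\mathrm{gr}\,\mathcal E_{\mathcal K}$. The first is flat. The second is stable under all $\exp(\kappa\theta)$, and it coincides with $\Sigma$ over $C$.

The orbit is dense in $\Sigma$ and consists of pairs of kind (I). So the small pairs in $\Sigma_{\rm gr}$ form a nonempty set of dimension $\ge\dim\Sigma-1$.

In characteristic zero, an exact tensor filtration on a fiber functor splits [Sa, IV.2.4]. A splitting of the Hodge filtration on $D\otimes\Omega$ identifies $\Sigma_{\rm gr}$ with $\Sigma_{\rm dR}$. It carries small pairs into the rational set
$$Y:=\{(N_1,A_1)\in\mathrm{Fl}_c:\ N_1\subset F^{-1},\ A_1\subset N_1+F^0\}.$$
So $\Sigma_{\rm dR}\cap Y$ is nonempty of dimension $\ge\dim\Sigma-1$.

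We now work over $\Omega$. The vector space $\mathcal V_c$ acts on $\mathrm{Fl}_c$ by translating the vectors over $c$. Consider
$$W:=\{(y,v)\in\Sigma_{\rm dR}\times\mathcal V_c:\ v\cdot y\in Y\}.$$
By the lemma in 4.2, the fibers of $W$ over horizontal $v$ are nonempty of dimension $\ge\dim\Sigma-1$. These $v$ are Zariski dense, so
$$\dim W\ge\dim\Sigma+\dim\mathcal V_c-1 .$$

The fiber of $W$ over $y=(N_1,A_1)$ is empty unless $N_1\subset F^{-1}$. When nonempty it is a coset of
$$\mathcal V_c\cap(N_1+F^0\mathcal H)\ \subset\ F^{-1}\mathcal V_c\ \subsetneq\ \mathcal V_c .$$
Comparing dimensions, we find a subset of $\Sigma_{\rm dR}$ of full dimension on which $N_1\subset F^{-1}$ and the first inclusion is an equality. Since $\Sigma_{\rm dR}$ is flat, this subset contains a horizontal point $(N_1,A_1)$.

Apply the projector $\pi$ of 3.2(iii). We get $F^{-1}\mathcal V_c=\pi(N_1)+F^0\mathcal V_c$, and therefore
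$$F^{-1}\mathcal E_c=\pi(N_1)+F^0\mathcal E_c .$$
The first summand is $\nabla$-stable, so Griffiths transversality shows that $F^{-1}\mathcal E_c$ is $\nabla$-stable. By 3.2(i) it contains $\mathcal V_c$, a contradiction. $\square$

**4.4. Lemma.** *Let $\xi$ lie over the Gauss point. After shrinking the chart, $L_\xi\subset L_{\xi'}$ for all $\xi'\in\mathcal M$, with equality when $\xi'$ lies over the Gauss point.*

*Proof.* Put $L':=L_\xi$. It is $G_{\mathcal K}$-stable, and shrinking the chart does not change it. We first show that it becomes $\Pi$-stable.

Shrink so that the chart has no cusps and $\mathcal L$ has constant Newton polygon. Then $D(L')$ extends to a sub-$F$-isocrystal $\mathcal L'\subset\mathcal L$ (cf. [DvH, §3.2]). Here is the argument. Passing to an exterior power, we may assume that $D(L')$ has rank one. It then embeds in a graded piece of the slope filtration [K2]. Up to a twist, that piece corresponds to a representation of the fundamental group of the special fiber, so its subobjects extend from the generic point. Thus $D(L')$ extends as an $F$-isocrystal. Its map to $\mathcal L$ extends by de Jong's full faithfulness theorem [dJ, Theorem 1.1].

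Let $\mathsf M\subset\mathcal L$ be a Fontaine–Laffaille lattice, and give $\mathsf M':=\mathsf M\cap\mathcal L'$ the induced filtration. After shrinking, $\mathsf M/\mathsf M'$ and $\mathrm{gr}\,\mathsf M'$ are projective. One has $\varphi(F^i\mathsf M')\subset p^i\mathsf M'$.

The Hodge and Newton degrees of $D(L')$ agree. So the determinant of the divided Frobenius on $\mathsf M'$ is a unit at the Gauss point, and we shrink so that it is a unit in $R$. Then $\mathsf M'$ is a Fontaine–Laffaille submodule. It defines a $\Pi$-stable subspace of $L$ with the same $D$ as $L'$, and this subspace must be $L'$.

By 4.1(b), $L_{\xi'}=L'$ for all $\xi'$ over the Gauss point. Since $\bar R$ is integral over $R$, the sup norm on $\mathcal O$ is attained at such points. So the functions obtained by pairing $L'$ with $\mathcal I$ vanish on all of $\mathcal M$. $\square$

**4.5.** Choose a $\pi_1(S_k)$-invariant norm on $E$ and a norm on $\Lambda$. For a subspace $A\not\subset H$ of a stalk of $E$, set
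$$\delta(A):=\inf_{e\in A\smallsetminus H}\|e\|/\|\bar e\|,$$
where $\bar e$ is the image of $e$ in $\Lambda$.

A sequence in $S(\overline{\mathbb Q}_p)$ tends to the Gauss point if and only if it eventually leaves every finite union of closed discs as in 3.3.

**Corollary.** *Let $s_j\in S(\overline{\mathbb Q}_p)$ tend to the Gauss point. Let $A_j\subset E_{s_j}$ be stable under an open subgroup of the Galois group, with Hodge–Tate degrees in $\{0,-1\}$. Suppose each $A_j$ maps onto a line in $\Lambda$ spanned by a transcendental vector. Then neither of the following can hold:*

*(i) all nonzero elements of $\Lambda$ are transcendental and $\delta(A_j)$ is bounded;*

*(ii) the reductions of the $s_j$ eventually leave every finite set.*

*Proof.* Passing to a subsequence, we may assume that the $s_j$ lie in one chart and that $N_j:=A_j\cap H$ has constant dimension $n$. In case (ii), shrink the chart as in 4.4; it still contains almost all $s_j$.

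Lift $s_j$ to $\xi_j\in\mathcal M$. By 4.1(c), $w_j:=\omega(N_j,A_j)^d$ lies in $L_{\xi_j}$. Every accumulation point of the $\xi_j$ lies over the Gauss point.

(i) Let $(\xi,N,A)$ be an accumulation point of $(\xi_j,N_j,A_j)$ in the compact space $\mathcal M\times\mathrm{Fl}(\mathbb Q_p)$. Since $\delta(A_j)$ is bounded, $A\not\subset H$. By 4.1(a), $\omega(N,A)^d\in L_\xi$. This contradicts 4.3.

(ii) Let $L'$ be the common value of $L_\xi$ over the Gauss point, and let $L''$ be a complement. We have $L'\subset L_{\xi_j}$ by 4.4, and $w_j\notin L'$ by 4.3. So $L_{\xi_j}$ meets the unit sphere of $L''$. By compactness and 4.1(a), so does $L_\xi=L'$ for some $\xi$ over the Gauss point, which is absurd. $\square$

## §5. Two primes

**5.1.** Fix distinct good primes $\ell$ and $p$, each with its embedding of $k$. Let $E^\flat\subset E_\ell$ be the largest lisse subsheaf on $S_k$ all of whose $\ell$-adic degrees are $\ge-1$. Put $\bar E:=E_\ell/E^\flat$, and write $\bar H$, $\bar\Lambda$ for the objects attached to it in 2.2.

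Every nonzero subsheaf of $\bar E$ has a degree $\le-2$. Applying this to the subsheaves $E_c$, we see that every nonzero $c\in\bar\Lambda$ is transcendental. A transcendental $z\in\Lambda_{\mathbb Q}$ has nonzero image in $\bar\Lambda$, since otherwise $E^\flat$ would contain $V_z\otimes\mathbb Q_\ell$, contrary to 3.2(ii).

Let $s\in S(\bar k)$ be Kummer at $\ell$ for such a $z$, and let $A\subset\bar E_s$ be the image of (2.3.1). The number $\delta(A)$ is defined. It does not change when $s$ and $A$ are transported by an embedding of $\bar k$ over $k$.

**Lemma.** *For every closed point $x\in\bar{\mathcal S}_{\mathbb F_p}$ there is a constant $C_x$ with the following property. If some conjugate of $s$ in $S(\overline{\mathbb Q}_p)$ reduces to $x$, then $\delta(A)\le C_x$.*

*Proof.* Let $\pi_x$ be the fundamental group of the henselization of $\bar{\mathcal S}$ at $x$, with the cusp removed if there is one. It is $\hat{\mathbb Z}$ or, by Abhyankar's lemma, an extension of $\hat{\mathbb Z}$ by tame inertia. It acts on $\bar E$.

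Let $\bar E^x\subset\bar E$ be the space of vectors fixed by some open subgroup of $\pi_x$. The sheaf $\bar H$ is pure of weight $-1$ modulo $p$, so its inertia invariants at $x$ have weights $\le-1$ [De, 1.8.1]. Hence $\bar E^x\to\bar\Lambda$ is injective, and $\|e\|\le C_x\|\bar e\|$ on $\bar E^x$ for some $C_x$.

Transport $s$, $J$ and $P$ to a finite extension $K$ of $\mathbb Q_p$ so that $s$ reduces to $x$. The group $J(K)$ has a pro-$p$ subgroup of finite index, so $K_\ell(P)$ splits over $K$. Thus $A$ contains a vector $e$ over $z$ which is fixed by $\mathrm{Gal}(\bar K/K)$. This group has open image in $\pi_x$; at a cusp this is because $t(s)$ has positive valuation. So $e\in\bar E^x$, and $\delta(A)\le C_x$. $\square$

**5.2.** *Proof of the theorem in 1.3.* Suppose there are infinitely many distinct exceptional points $s_j$. By 2.3, $s_j\in S(\bar k)$, and $s_j$ is Kummer at $\ell$ and at $p$ for a transcendental $z_j\in\Lambda_{\mathbb Q}$. By 2.4, $[k(s_j):k]\to\infty$. Let $A_j\subset\bar E_{s_j}$ be as in 5.1. Passing to a subsequence, we may assume that $\delta(A_j)$ is either bounded or tends to infinity.

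Suppose $\delta(A_j)$ is bounded. We work at $\ell$. The point $s_j$ has $[k(s_j):k]$ conjugates in $S(\overline{\mathbb Q}_\ell)$, all Kummer for $z_j$. By 3.3, a finite union of closed discs contains a bounded number of them. So we can choose one conjugate of each $s_j$ in such a way that the resulting sequence tends to the Gauss point. This contradicts 4.5(i) for $\bar E$.

Suppose $\delta(A_j)\to\infty$. We work at $p$. Choose any conjugates of the $s_j$ in $S(\overline{\mathbb Q}_p)$. By the lemma in 5.1, their reductions eventually leave every finite set, so in particular they tend to the Gauss point. The images of the maps (2.3.1) for $q=p$ then contradict 4.5(ii) for $E_p$. $\square$
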